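\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\nEis}{\mathrm{nEis}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Dlis}{\mathrm{D}_{\mathrm{lis}}}
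\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\LG}{{}^{L}G}
\newcommand{\LT}{{}^{L}T}
\newcommand{\hgt}[1]{\langle 2\hat\rho,#1\rangle}

\title[A Functional Equation and Hecke Eigensheaves]{Geometric Eisenstein Series, the Functional Equation, and Hamann's Hecke Eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hamann \cite{Ham} showed that the geometric Eisenstein series of a generic regular toral parameter is a perverse filtered Hecke eigensheaf on the stack of $G$-bundles on the Fargues--Fontaine curve, and he computed its stalks and its Verdier dual. We give a short proof. It starts from a functional equation, which we deduce in rank one from the classical intertwining operator by means of a minuscule Hecke operator. The proof uses no Drinfeld compactifications, Zastava spaces, second adjointness or tilting modules. It also removes the assumed compatibility with a classical local Langlands correspondence, and it shows that the filtration always splits.
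\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Functional Equation over Function Fields}
Let $G$ be a split reductive group with Borel $B$ and maximal torus $T$. Braverman and Gaitsgory \cite{BG} turn a $\hat T$-local system on a smooth projective curve into a Hecke eigensheaf on $\Bun_G$ by pushing forward from Drinfeld's compactification of $\Bun_B$. When the local system is regular, they prove that the result does not change if the local system is moved by the Weyl group \cite[Theorem~2.2.4]{BG}. In their theory this functional equation comes after the construction of the eigensheaf. We will see that over the Fargues--Fontaine curve it can be proved first, without a compactification, and that it then determines the eigensheaf.

\subsection{Eisenstein Eigensheaves over the Fargues--Fontaine Curve}
Let $G/\Qp$ be a quasi-split connected reductive group with Borel $B=TU$ and relative Weyl group $W_G$. Write $\LG=\hat G\rtimes Q$, where $Q$ is the Galois group of the splitting field. As in \cite{Ham}, let $\ell\neq p$ be a prime not dividing $|Q|$, and let $\Lambda$ be a $\mathbb Z_\ell[\sqrt p]$-algebra of the form
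\[ \cO_F/\varpi^n\ \ (\cO_F\text{ a discrete valuation ring}),\qquad \cO_F,\qquad\text{or}\qquad F, \]
with $F/\mathbb Q_\ell$ algebraic. In the first case we call $\Lambda$ \emph{torsion}.

Let $\phi_T:W_{\Qp}\to\LT(\Lambda)$ be an $L$-parameter, $\chi:T(\Qp)\to\Lambda^*$ its character, and $\phi$ its composite with $\LT\to\LG$. We assume that $\phi_T$ is \emph{integral}, meaning that it is defined over $\cO_F$ if $\Lambda=F$. It therefore has a reduction with values in $\LT(\Fl)$. If $\alpha$ is a coroot of $G$ with field of definition $E_\alpha$, let $\psi_\alpha$ be the character by which $W_{E_\alpha}$ acts on the root space $\hat{\mathfrak g}_\alpha$ through $\mathrm{Ad}\circ\phi_T$.

\begin{definition}[\cite{Ham}]\label{def:generic}
The parameter $\phi_T$, or the character $\chi$, is \emph{generic} if $R\Gamma(W_{E_\alpha},\psi_\alpha)=0$ for all coroots $\alpha$. It is \emph{regular} if $\chi$ has trivial stabilizer in $W_G$. For $V\in\Rep_\Lambda(\LG^I)$, it is \emph{strongly $V$-regular} if the sum of the nonzero $\hat T^I$-weight spaces of $V^\vee\otimes V$, with $W_{\Qp}^I$ acting through $\phi_T$, has no cohomology.
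\end{definition}

Consider the maps $\Bun_T\xleftarrow{\mathfrak q}\Bun_B\xrightarrow{\mathfrak p}\Bun_G$. The stack $\Bun_T$ is a disjoint union of copies $\Bun_T^\nu$ of $[*/T(\Qp)]$, indexed by $\nu\in B(T)$. Let $\mathfrak p^\nu$ and $\mathfrak q^\nu$ be the restrictions of the two maps to $\Bun_B^\nu=\mathfrak q^{-1}(\Bun_T^\nu)$. For torsion $\Lambda$, the normalized Eisenstein series of $\phi_T$ is
\begin{equation}\label{eq:eis}
\nEis(\cS_{\phi_T})=\bigoplus_{\nu\in B(T)}\E^\nu(\chi),\qquad
\E^\nu(\chi):=\mathfrak p^\nu_!\,\mathfrak q^{\nu*}(\chi\delta_B^{1/2})[\hgt{\nu}].
\end{equation}
For $b$ in the image $B(G)_\un$ of $B(T)\to B(G)$, the group $J_b$ is the Levi factor $M_b$ of a standard parabolic $P_b$, and has the Borel $B_b=B\cap M_b$. We put
\[ \sigma_b(\chi):=i_{B_b}^{J_b}(\chi)\otimes\delta_{P_b}^{-1/2}[-\hgt{\nu_b}]. \]

\begin{theorem}[\S\ref{s:coeff}]\label{thm:main}
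Let $\phi_T$ be integral with generic regular reduction. There is a sheaf $\nEis(\cS_{\phi_T})\in\Dlis(\Bun_G,\Lambda)$, given by \eqref{eq:eis} for torsion $\Lambda$ and by passage to the limit and extension of scalars in general, with the following properties.
\begin{enumerate}
\item Its stalk at $b$ is $\bigoplus_{w\in W_G/W_{M_b}}\sigma_b(w^{-1}\chi)$ if $b\in B(G)_\un$, and is zero otherwise.
\item It is perverse, and $\DD_{\Bun_G}\nEis(\cS_{\phi_T})\simeq\nEis(\cS_{\phi_T^\vee})$.
\item It is a filtered eigensheaf. That is, for every finite set $I$ and $V\in\Rep_\Lambda(\LG^I)$, the sheaf $T_V\nEis(\cS_{\phi_T})$ has a $W_{\Qp}^I$-equivariant filtration with graded pieces $\nEis(\cS_{\phi_T})\boxtimes(V_{\mathbf o}\circ\phi_T^{\boxtimes I})$. Here $\mathbf o$ runs over the $I$-tuples of Galois orbits of weights, and $V_{\mathbf o}$ is the sum of the corresponding weight spaces. The filtration is compatible with maps of representations, with fusion, and with composition of Hecke operators.
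\item The filtration has a canonical splitting
\[ \eta_V:T_V\nEis(\cS_{\phi_T})\simeq\nEis(\cS_{\phi_T})\boxtimes r_V\circ\phi^{\boxtimes I}. \]
The $\eta_V$ have the same three compatibilities, so $\nEis(\cS_{\phi_T})$ is a Hecke eigensheaf with eigenvalue $\phi$.
\item The splitting is unique if $\phi_T$ is strongly $V$-regular, or if $V=\boxtimes_iV_i$ and $\phi_T$ is strongly $V_i$-regular for each $i$.
\end{enumerate}
\end{theorem}

This contains the main theorem of \cite{Ham} (Theorem~1.12 and its form in \S9). That theorem assumes that the Fargues--Scholze correspondence for all the groups $J_b$ comes from a well-behaved local Langlands correspondence. It also asserts the splitting only for tilting modules $V$ that satisfy a further regularity condition. Neither restriction is needed here. In particular, we obtain \cite[Conjecture~1.20]{Ham} for the coefficients and parameters above.

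The central step is the following.

\begin{theorem}[Theorem \ref{thm:FE}]
If $\Lambda$ is torsion and $\chi$ has generic regular reduction, then $\E^\nu(\chi)\simeq\E^{w\nu}(w\chi)$ for all $\nu\in B(T)$ and $w\in W_G$.
\end{theorem}

It is enough to prove this in relative rank one. There, for central $\nu$, it is the classical isomorphism $i_B^G(\chi)\simeq i_B^G(w\chi)$. A generalized eigenspace of the Weil group in a minuscule Hecke operator then carries this isomorphism from each $\nu$ to the next, much as a translation functor does in Lie theory.

The rest follows in three steps. First, we may move $\nu$ to the chamber in which all $B$-bundles split, and read off the stalks. Second, the stalks and the opposite chamber show that the summands $\E^\nu(\chi)$ are mutually orthogonal. The Hecke filtration therefore splits, provided that we look at one summand at a time. Third, each $\E^\nu(\chi)$ is then a direct summand of a Hecke translate of some $\E^{\nu'}(\chi)$ with $\nu'$ far from the walls. This reduces Verdier duality to strata on which $J_b$ is a torus, where class field theory replaces the local Langlands correspondence.

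In \cite{Ham} the functional equation is a consequence of the computation of the stalks. That computation rests on the compatibility assumption, on a geometric lemma proved with Zastava spaces, and on a finiteness theorem of Hamann--Hansen--Scholze \cite{HHS}, which in turn requires Drinfeld's compactification. Verdier duality is then obtained from geometric second adjointness \cite{HHS,Tak}. We use none of these, and no result of \cite{Ham}. Our inputs are the foundations in \cite{FS}, class field theory for tori, the dualizing complex of a Harder--Narasimhan stratum \cite{HI}, and the Plancherel measure of complex principal series in rank one \cite{KS}. They are stated in \S\ref{s:sheaves}, \S\ref{s:satake} and Appendix~\ref{s:app}.

Several ingredients come from earlier work. The filtration in (3) is Hamann's; our construction of it follows the proof of \cite[Theorem~IX.7.2]{FS}. Reduction of a functional equation to rank one is classical and is used in \cite{BG}. The descriptions in \S\ref{s:BunB} are known; see \cite{HI,HHS,Tak}. The orthogonality and cleanness that we prove are instances of conjectures of Hansen \cite[\S2.1]{Han} and Hamann--Lee \cite[Conjecture~6.4]{HL}. For $\mathrm{GL}_n$, Nguyen \cite{Ng} and Zou \cite{Zou2} prove such statements for more general parameters, using the cohomology of Shimura varieties. They also proceed one step at a time, through isotypic parts for the Weil group of a minuscule Hecke operator, and this is the closest precedent for \S\ref{s:rankone}. Yang--Zhu \cite{YZ} obtain a related splitting for unramified groups from the unipotent categorical correspondence.

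Section \ref{s:notation} fixes notation. Section \ref{s:BunB} treats the two extreme components of $\Bun_B$, and \S\ref{s:filt} constructs the filtration. We prove the functional equation and compute the stalks in \S\ref{s:FE}, treat Verdier duality in \S\ref{s:dual}, and finish the proof of Theorem~\ref{thm:main} in \S\ref{s:eigen}.

\section{Notation}\label{s:notation}
\begin{itemize}
\item $\Gamma$ is the absolute Galois group of $\Qp$, so that $B(T)=\mathbb X_*(T)_\Gamma$. The sum of the positive roots is $2\hat\rho$. All stacks are over $*=\mathrm{Spd}\,\overline{\mathbb F}_p$, and all functors are derived. The functor $\mathfrak p_!$ exists by \cite[Lemma~4.1]{AL}.
\item For a parabolic $P$ with unipotent radical $N$ we put $\delta_P=|\det(\mathrm{Ad}\,|\,\mathrm{Lie}\,N)|$, and $i_P^G$ is normalized induction. We write $(w\chi)(t)=\chi(w^{-1}tw)$; this is $\chi^w$ in \cite{Ham}.
\item Class field theory is normalized so that $|\cdot|$ corresponds to $\Lambda(1)$. If $\mu\in\mathbb X_*(T)$ is defined over $L$, the character $\mu\circ\phi_T$ of $W_L$ corresponds to the character $\chi\circ\Nm_{L/\Qp}\circ\mu$ of $L^*$.
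\item For $b\in B(G)$, $\nu_b$ is the dominant Newton point, $M_b$ is its centralizer, $P_b=M_bB$, and $d_b=\hgt{\nu_b}$. The inclusion of the stratum is $j_b:\Bun_G^b\to\Bun_G$. Harder--Narasimhan slopes are the negatives of Newton slopes.
\item From now on, the words \emph{generic} and \emph{regular} refer to the reduction of the parameter.
\end{itemize}

\subsection{Unramified Elements and Toral Parameters}
The first lemma is \cite[Lemma~4.2.2]{XZ} for unramified groups; see also \cite[\S2.1]{Ham}.

\begin{lemma}\label{lem:BT}
Each $b\in B(G)_\un$ has a unique preimage $b_T\in B(T)$ with dominant Newton point. The map $w\mapsto wb_T$ identifies $W_G/W_{M_b}$ with the fiber over $b$, and $J_b\simeq M_b$.
\end{lemma}
\begin{proof}
The coroot lattice has a $\Gamma$-stable basis, so its coinvariants are torsion-free and inject into $\mathbb X_*(T)^\Gamma_{\mathbb Q}$. Hence an element of $B(T)$ is determined by its Newton point and its image in $\pi_1(G)_\Gamma$. This gives the first two claims. The group $B(T/Z(M_b))$ is torsion-free for the same reason. The image of $b_T$ in it has Newton point zero and so vanishes, which makes the inner twist $J_b$ of $M_b$ trivial.
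\end{proof}

By Tate duality and the Euler characteristic formula, $\chi$ is generic if and only if no $\psi_\alpha$ reduces to $1$ or to $|\cdot|_{E_\alpha}$. We have $\psi_{-\alpha}=\psi_\alpha^{-1}$. The parameter of $w\chi$ is the conjugate of $\phi_T$ by a lift of $w$ to the normalizer $N(\hat T)$. So the set of generic regular characters is stable under $W_G$ and under inversion.

\begin{lemma}\label{lem:bruhat}
Let $\phi_T,\phi_T'$ be toral parameters over $\Fl$ with characters $\chi,\chi'$. Suppose that $g\phi g^{-1}=\phi'$ for some $g\in\hat Bw\hat B$. Then $w\in W_G$ and $\chi'=w\chi$.
\end{lemma}
\begin{proof}
There is a unique $n\in N(\hat T)$ with $g\in\hat Un\hat U$. For $\gamma\in W_{\Qp}$, the map $x\mapsto\phi'(\gamma)x\phi(\gamma)^{-1}$ preserves $N(\hat T)$, permutes the double cosets of $\hat U$, and fixes $g$. So it fixes $n$. Thus $w$ is $\Gamma$-invariant and $n\phi_Tn^{-1}=\phi'_T$.
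\end{proof}

\subsection{Sheaves on $\Bun_G$}\label{s:sheaves}
We use the following facts. In (B2) and (B3), $\Lambda$ is torsion.
\begin{enumerate}
\item[(B1)] The Newton point is semicontinuous. Thus the union $\cU_c$ of the strata with $d_b\le c$ is open, and if $b'$ is in the closure of $b$ then $\nu_{b'}-\nu_b$ is a nonnegative combination of simple coroots. The stratum $\Bun_G^b$ is the classifying stack of $J_b(\Qp)\ltimes\mathcal J_b^{>0}$, where $\mathcal J_b^{>0}$ is the group of sections of the twisted unipotent radical of $P_b^-$. Sheaves on it are complexes of smooth $J_b(\Qp)$-representations \cite[Theorem~III.2.3, \S III.5, Proposition~V.2.2]{FS}.
\item[(B2)] Let $[*/J_b(\Qp)]\subset\Bun_{M_b}$ be the open stratum of the reduction of $b$ with Newton point $\nu_b$. Let $q_b:\mathcal M_b\to[*/J_b(\Qp)]$ be its preimage in $\Bun_{P_b}$. Then $\pi_b:\mathcal M_b\to\Bun_G$ is cohomologically smooth, and $q_{b*}$ is restriction to the section of split bundles \cite[Theorem~V.3.7, Proposition~V.4.2, Corollary~V.4.3]{FS}.
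\item[(B3)] The dualizing complexes of $\Bun_G$ and $\Bun_G^b$ are $\Lambda$ and $\delta_{P_b}^{-1}[-2d_b]$ \cite[Proposition~1.1, Corollary~1.7]{HI}. Hence $\DD(j_{b!}\sigma_b(\chi^{-1}))\simeq j_{b*}\sigma_b(\chi)$, where $\DD=\DD_{\Bun_G}=R\mathcal Hom(-,\Lambda)$.
\item[(B4)] The category $\Dlis(\Bun_G,\Lambda)$ is generated by compact objects that corepresent the functors $A\mapsto(j_b^*A)^K$, for $K\subset J_b(\Qp)$ open and pro-$p$. The functors $j_{b!}$ preserve compact objects. A sheaf $A$ is universally locally acyclic (ULA) if and only if $\RHom(C,A)$ is perfect for all compact $C$. Bernstein--Zelevinsky duality gives $\RHom(C,\DD A)=\RHom(\DD_{\mathrm{BZ}}C,A)^\vee$ \cite[\S VII.7]{FS}. It follows that $\DD$ preserves ULA sheaves, and that on them it commutes with extension of scalars.
\item[(B5)] Hecke operators preserve colimits and ULA sheaves and commute with extension of scalars. For $V\in\Rep_\Lambda(\hat G)$ we have $\DD T_V\simeq T_{V^\dagger}\DD$, where $V^\dagger$ is the dual of the Chevalley twist of $V$ and so has the same weights as $V$ \cite[Theorem~IX.2.2]{FS}.
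\end{enumerate}
Until \S\ref{s:coeff}, $\Lambda$ is torsion.

\section{The Extreme Components of $\Bun_B$}\label{s:BunB}
In this section and the next, $\chi$ is an arbitrary smooth character. Let $P$ be a standard parabolic with Levi factor $M$. Since $\Bun_B=\Bun_P\times_{\Bun_M}\Bun_{B\cap M}$, base change gives
\begin{equation}\label{eq:trans}
\E^\nu(\chi)\simeq\mathfrak p_{P!}\,\mathfrak q_P^*\,\E^\nu_M(\chi\delta_P^{1/2})[\langle2\hat\rho-2\hat\rho_M,\nu\rangle],
\end{equation}
where $\E_M^\nu$ is formed for the group $M$.

\begin{proposition}\label{prop:extreme}
Let $b\in B(G)_\un$.
\begin{enumerate}
\item There is $r\in W_G$ such that $\E^{rb_T}(r\chi)\simeq j_{b!}\sigma_b(\chi)$ for all $\chi$. If $b$ is basic, then $r=1$.
\item There is an invertible object $\mathcal L_b\in\D(J_b(\Qp),\Lambda)$ such that, for all $\chi$ and all $A\in\D(\Bun_G)$,
\[ \RHom(\E^{b_T}(\chi),A)\simeq\RHom(\sigma_b(\chi),j_b^*A\otimes\mathcal L_b). \]
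\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $B'$ be the Borel generated by $B_b$ and the unipotent radical of $P_b^-$, and choose $r$ with $rB'r^{-1}=B$. Conjugation identifies $\E^{rb_T}(r\chi)$ with the sheaf defined by \eqref{eq:eis} from the triple $(B',b_T,\chi)$. The roots of $B'$ are nonpositive on $\nu_b$. So the unipotent radical of $B'$, twisted by the $T$-bundle of $b_T$, is a successive extension of vector bundles of nonnegative slopes. Its torsors are trivial $v$-locally on the base \cite[Proposition~II.2.5]{FS}. Hence $\Bun_{B'}^{b_T}$ is the classifying stack of $B_b(\Qp)\ltimes\mathcal J_b^{>0}$, and pushforward to $\Bun_G^b$ is unnormalized induction from $B_b$ to $J_b$. Finally $\delta_{B'}=\delta_{B_b}\delta_{P_b}^{-1}$ on $T(\Qp)$, and the sum of the roots of $B'$ takes the value $-d_b$ on $\nu_b$.

(2) Apply \eqref{eq:trans} to $P_b$, and apply (1) to the group $M_b$, in which $b_T$ is basic. This gives $\E^{b_T}(\chi)\simeq\pi_{b!}q_b^*(\sigma_b(\chi)\otimes\delta_{P_b}[2d_b])$. By (B2), the right adjoint $q_{b*}\pi_b^!$ of $\pi_{b!}q_b^*$ is $j_b^*$ tensored with an invertible object.
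\end{proof}

\section{The Hecke Filtration}\label{s:filt}

\subsection{Class Field Theory and Geometric Satake}\label{s:satake}
Let $L/\Qp$ be a finite extension and $Q_L$ the image of $W_L$ in $Q$. Let $I$ be a finite set and $V\in\Rep_\Lambda((\hat G\rtimes Q_L)^I)$. For $H\in\{G,B,T\}$, let $\Hck_H\to\Div_L^I$ classify modifications $\F_1\dashrightarrow\F_2$ of $H$-bundles along the divisors $(D_i)_{i\in I}$. Let $\Gr_H$ be the Grassmannian obtained by taking $\F_2$ trivial. The operator $T_V$ pulls back along $\F_1$, tensors with the Satake sheaf $\cS_V$, and pushes forward along $(\F_2,(D_i))$. It takes values in the full subcategory $\D(\Bun_G)^{BW_L^I}$ of $\D(\Bun_G\times\Div_L^I)$.

We use the sign conventions of \cite{Ham}. The weight $(\mu_i)$ of $\hat T^I$ corresponds to the modifications of $T$-bundles with $\F_1=\F_2(-\sum\mu_iD_i)$. The class of $\F_1$ in $B(T)$ is then the class of $\F_2$ plus $\sum\mu_i$. We call $\hgt{\sum\mu_i}$ the \emph{degree}; it is a locally constant function on $\Hck_T$ and on $\Hck_B$. We need three facts.
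\begin{enumerate}
\item[(S1)] The sheaf $\cS_{\phi_T}$ on $\Bun_T$ that equals $\chi$ on every component is a Hecke eigensheaf with eigenvalue $\phi_T$ \cite[\S9.2]{Fa}, \cite{Zou1}.
\item[(S2)] The map $\Gr_B\to\Gr_G$ is bijective on geometric points. On the locus of a given degree it is a locally closed immersion, and the degree is semicontinuous on $\Gr_G$ \cite[Proposition~VI.3.1]{FS}.
\item[(S3)] The constant term of $\cS_V$, that is, the $!$-pushforward of $\cS_V|_{\Gr_B}$ to $\Gr_T$, is
\[ \bigoplus_{\mathbf o=(\mu_i)}\cS_{V_{\mathbf o}}\otimes\bigl(\boxtimes_i\Lambda(-\langle\hat\rho,\mu_i\rangle)\bigr)\bigl[-\hgt{\textstyle\sum\mu_i}\bigr]. \]
This is natural in $V$, $I$ and $L$, and compatible with fusion \cite[Propositions~VI.7.13, VI.9.6, VI.12.1, Theorem~VI.11.1]{FS}.
\end{enumerate}
For example, for the standard representation of $\mathrm{GL}_2$ the weight $(1,0)$ corresponds to the affine line in $\mathbb P^1$. It contributes $R\Gamma_c(\mathbb A^1,\Lambda(\frac12)[1])=\Lambda(-\frac12)[-1]$.

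\subsection{Construction of the Filtration}
For $\mu\in B(T)$, let $V[\mu]$ be the sum of the weight spaces of $V$ whose weight $(\mu_i)$ has $\sum\mu_i$ mapping to $\mu$. Let $V[\mu]_\phi$ denote this module with $W_L^I$ acting through $\phi_T$, and put $V_{\le m}=\bigoplus_{\hgt\mu\le m}V[\mu]$.

\begin{proposition}\label{prop:filt}
The sheaf $T_V\E^\nu(\chi)$ has a finite increasing $W_L^I$-equivariant filtration with
\begin{equation}\label{eq:gr}
\gr_n\,T_V\E^\nu(\chi)\simeq\bigoplus_{\hgt\mu=n}\E^{\nu-\mu}(\chi)\boxtimes V[\mu]_\phi.
\end{equation}
\begin{enumerate}
\item The filtration and \eqref{eq:gr} are natural in $V$, $I$ and $L$.
\item Let $V'$ be a second representation, with index set $I'$. The filtration of $T_{V\boxtimes V'}\E^\nu(\chi)=T_VT_{V'}\E^\nu(\chi)$ extends to compatible filtrations of the sheaves $T_V(\Fil_mT_{V'}\E^\nu(\chi))$, whose graded pieces are given by \eqref{eq:gr} for $V\boxtimes V'_{\le m}$. On $T_V(\gr_mT_{V'}\E^\nu(\chi))$ they induce the filtration and the isomorphisms \eqref{eq:gr} attached to $V$, with the index shifted by $m$.
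\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z$ classify a point $\F_1\dashrightarrow\F_2$ of $\Hck_G$ together with a reduction of $\F_1$ to a point of $\Bun_B^\nu$. By base change, $T_V\E^\nu(\chi)$ is the $!$-pushforward of
\[ \chi\delta_B^{1/2}[\hgt\nu]\otimes\cS_V \]
along $Z\to\Bun_G\times\Div_L^I$. Locally we may trivialize the $B$-bundle near the divisors and apply (S2), with the roles of $\F_1$ and $\F_2$ exchanged. So $Z$ is stratified by the stacks $Z_n\subset\Hck_B$ of modifications of degree $n$ with source in $\Bun_B^\nu$. The loci $Z_{\le n}$ are open, because the degree of a saturated line subbundle can only rise under specialization. Let $\Fil_n$ be the pushforward from $Z_{\le n}$. Then $\gr_n$ is the pushforward from $Z_n$.

We compute it in two steps. Put $Y=\Hck_T\times_{\Bun_T}\Bun_B$, using $\F_2$. By Beauville--Laszlo gluing, $\Hck_B\to Y$ is a base change of
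\[ [L^+B\backslash\Gr_B]\longrightarrow[L^+B\backslash\Gr_T]. \]
The group $L^+U$ acts trivially on $\Gr_T$ and is filtered by affine spaces. Hence sheaves on $[L^+B\backslash\Gr_T]$ are the same as sheaves on $[L^+T\backslash\Gr_T]$ \cite[Proposition~VI.4.1]{FS}. The pushforward of $\cS_V$ to $Y$ is therefore pulled back from the constant term (S3).

The map $Y\to\Bun_B\times\Div^I_L$ is a base change of $\Hck_T\to\Bun_T\times\Div_L^I$. So $\gr_n$ is obtained as follows: apply the Hecke operator for $T$ given by the degree $n$ part of (S3) to the sheaf $\chi\delta_B^{1/2}[\hgt\nu]$ on $\Bun_T^\nu$, and then apply $\mathfrak p_!\mathfrak q^*$. The Hecke operator is computed by (S1). On the weight $(\mu_i)$, the character $\delta_B^{1/2}$ contributes $\boxtimes_i\Lambda(\langle\hat\rho,\mu_i\rangle)$, which cancels the Tate twist in (S3). The total shift is $\hgt{\nu-\sum\mu_i}$. This proves \eqref{eq:gr}. The stratification does not depend on $V$ and is compatible with changing $I$ and $L$, so (1) follows from the naturality of (S1) and (S3).

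For (2), let $\widetilde Z$ classify chains $\F_1\dashrightarrow\F'\dashrightarrow\F_2$, with legs indexed by $I'$ and then by $I$, and with a reduction of $\F_1$ as above. Pushforward along $\widetilde Z\to Z$ takes $\cS_{V'}\otimes\cS_V$ to $\cS_{V\boxtimes V'}$. Stratify $\widetilde Z$ both by the total degree $n$ and by the degree $m$ of the first modification. The first stratification gives the filtration for $V\boxtimes V'$, and the second gives the sheaves $T_V(\Fil_m)$. For fixed $m$, the stratification by $n$ is the one used for $V$.

It remains to identify the filtration by $m$ on $\gr_n$. By the computation above, it comes from a filtration of the constant term of $\cS_{V\boxtimes V'}$ whose graded pieces are convolutions of constant terms. We must check that this is the filtration by the $V\boxtimes V'_{\le m}$, with its evident graded pieces. This is a statement about Satake sheaves for $T$, so it can be checked where the two sets of legs are disjoint \cite[Proposition~VI.9.3]{FS}. There it is the K\"unneth isomorphism that defines the compatibility with fusion in (S3).
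\end{proof}

Recall the excursion operator attached to $V\in\Rep_\Lambda(\LG^I)$, to maps $x:\Lambda\to V$ and $\xi:V\to\Lambda$ invariant under the diagonal $\hat G$, and to $(\gamma_i)\in W_{\Qp}^I$. It is the endomorphism $T_\xi\circ(\gamma_i)\circ T_x$ of the identity functor of $\D(\Bun_G)$.

\begin{corollary}\label{cor:exc}
This operator acts on $\E^\nu(\chi)$ by the scalar $\xi\circ(\phi(\gamma_i))_{i}\circ x$.
\end{corollary}
\begin{proof}
The three maps are filtered, by Proposition~\ref{prop:filt}(1); for $x$ and $\xi$, take $L$ to split $G$. The filtration for the trivial representation has only the piece $\gr_0$. So the composite equals its effect on $\gr_0$, which is given by \eqref{eq:gr}.
\end{proof}

\section{The Functional Equation and the Stalks}\label{s:FE}

\begin{theorem}\label{thm:FE}
If $\chi$ is generic regular, then $\E^\nu(\chi)\simeq\E^{w\nu}(w\chi)$ for all $\nu\in B(T)$ and $w\in W_G$.
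\end{theorem}

\subsection{Proof of the Functional Equation}\label{s:rankone}
\subsubsection{Reduction to rank one}
The hypothesis is stable under $W_G$, so we may assume that $w=s$ is a simple reflection. Let $P$ be the corresponding standard parabolic, with Levi factor $M$. The character $2\hat\rho-2\hat\rho_M$ is fixed by $s$ and is trivial on the coroots of $M$. Hence $\chi\delta_P^{1/2}$ is generic regular for $M$, and by \eqref{eq:trans} it suffices to prove the theorem for $M$.

So assume that $W_G=\{1,s\}$, and let $T_\ad=T/Z(G)$. The simple roots form one Galois orbit. Therefore the Dynkin diagram is a union of copies of $A_1$ or of copies of $A_2$, and $\Gamma$ permutes the fundamental coweights transitively. If $L$ is the field of definition of one of them, then $T_\ad\simeq\mathrm{Res}_{L/\Qp}\mathbb G_m$ and $B(T_\ad)=\mathbb Z$.

\subsubsection{Enlarging the center}
We may assume that this fundamental coweight lifts to a cocharacter $\lambda$ of $T$ defined over $L$. Indeed, it does so for the reductive group $G'=G\rtimes T_\ad$, with Borel $B'=B\rtimes T_\ad$ and torus $T'=T\times T_\ad$. The character $\chi'=\chi\boxtimes1$ is regular and has the same $\psi_\alpha$ as $\chi$. Since $G/B=G'/B'$, we have $\Bun_B=\Bun_G\times_{\Bun_{G'}}\Bun_{B'}$. The map $B(T)\to B(T')$ is injective. So for $\nu\in B(T)$, base change shows that the sheaves $\E^\nu_{G'}(\chi')$ and $\E_{G'}^{s\nu}(s\chi')$ pull back to $\E^\nu(\chi)$ and $\E^{s\nu}(s\chi)$ on $\Bun_G$. We replace $G$ by $G'$.

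\subsubsection{A translation functor}
The cocharacter $\lambda$ is minuscule. Let $V$ be the representation of $\hat G\rtimes Q_L$ with highest weight $\lambda$, where $Q_L$ fixes the highest weight vector. Let $\alpha$ be the simple coroot at the node of $\lambda$, so that $E_\alpha=L$. The weights of $V$ are
\[ \lambda,\ s\lambda\quad(\text{type }A_1),\qquad\qquad\lambda,\ \lambda-\alpha,\ s\lambda\quad(\text{type }A_2). \]
The group $Q_L$ fixes the pinning on the component of the diagram that contains $\alpha$. So it acts trivially on $V$, and $W_L$ acts through $\phi_T$ on the line of weight $\mu$ by $\mu\circ\phi_T$.

We claim that $(\lambda-\mu)\circ\phi_T$ has nontrivial reduction for each weight $\mu\ne\lambda$. For $\mu=\lambda-\alpha$ this character is $\psi_\alpha$, and the claim follows from genericity. For $\mu=s\lambda$, note that $t\mapsto t\cdot s(t)^{-1}$ factors as
\[ T(\Qp)\longrightarrow T_\ad(\Qp)=L^*\xrightarrow{\ \Nm_{L/\Qp}\circ(\lambda-s\lambda)\ }T(\Qp), \]
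as one sees on cocharacters. So the claim follows from regularity.

For each $\mu\neq\lambda$, choose $\gamma_\mu\in W_L$ on which the reductions of $\lambda\circ\phi_T$ and $\mu\circ\phi_T$ differ. The element
\[ a=\prod_{\mu\neq\lambda}\frac{\gamma_\mu-\mu\circ\phi_T(\gamma_\mu)}{\lambda\circ\phi_T(\gamma_\mu)-\mu\circ\phi_T(\gamma_\mu)}\in\Lambda[W_L] \]
acts by $1$ on $\lambda\circ\phi_T$ and by $0$ on the other $\mu\circ\phi_T$. Define an exact endofunctor of $\D(\Bun_G)$ by
\[ \Theta(A)=\operatorname{colim}\bigl(T_VA\xrightarrow{a}T_VA\xrightarrow{a}\cdots\bigr). \]
By Proposition~\ref{prop:filt}, $T_V\E^{\nu+\lambda}(\chi)$ has an equivariant filtration with graded pieces $\E^{\nu+\lambda-\mu}(\chi)\boxtimes(\mu\circ\phi_T)$. Replacing $\chi$ by $s\chi$ and $\mu$ by $s\mu$ does not change the character $\mu\circ\phi_T$. So the graded pieces of $T_V\E^{s(\nu+\lambda)}(s\chi)$ are $\E^{s(\nu+\lambda-\mu)}(s\chi)\boxtimes(\mu\circ\phi_T)$. In both cases only the piece with $\mu=\lambda$ survives in the colimit. Therefore
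\begin{equation}\label{eq:theta}
\Theta\,\E^{\nu+\lambda}(\chi)\simeq\E^\nu(\chi),\qquad\Theta\,\E^{s(\nu+\lambda)}(s\chi)\simeq\E^{s\nu}(s\chi).
\end{equation}

\subsubsection{The induction}
Let $k\in\mathbb Z=B(T_\ad)$ be the image of $\nu$. The statement is symmetric under $(\nu,\chi)\mapsto(s\nu,s\chi)$, which changes the sign of $k$, so we may assume $k\le0$. By \eqref{eq:theta}, the statement for $\nu+\lambda$ implies the statement for $\nu$. This reduces us to $k=0$. Then the image $b$ of $\nu$ is basic, $J_b=G$, and $s\nu=\nu$ by Lemma~\ref{lem:BT}. By Proposition~\ref{prop:extreme}(1), the two sheaves are $j_{b!}i_B^G(\chi)$ and $j_{b!}i_B^G(s\chi)$. They are isomorphic by Proposition~\ref{prop:inter}. \qed

\subsection{Consequences of the Functional Equation}
From now on $\chi$ is generic regular. Theorem~\ref{thm:FE} gives $\E^{wb_T}(\chi)\simeq\E^{rb_T}(rw^{-1}\chi)$. Together with Proposition~\ref{prop:extreme}(1), this determines every summand of the Eisenstein series.

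\begin{corollary}\label{cor:stalks}
For $b\in B(G)_\un$ and $w\in W_G$ we have $\E^{wb_T}(\chi)\simeq j_{b!}\sigma_b(w^{-1}\chi)$. In particular, the sheaves $\E^\nu(\chi)$ are ULA, and the sum \eqref{eq:eis} is locally finite.
\end{corollary}

\begin{proposition}\label{prop:orth}
Let $\LL,\LL'$ be local systems of finite free $\Lambda$-modules on $\Div_L^I$. The complex $\RHom(\E^\nu(\chi)\boxtimes\LL,\E^{\nu'}(\chi)\boxtimes\LL')$ vanishes if $\nu\ne\nu'$. If $\nu=\nu'$, it has no negative cohomology, and its $H^0$ is $\Hom_{W_L^I}(\LL,\LL')$.
\end{proposition}
\begin{proof}
The map $\Div_L^I\to*$ is proper and cohomologically smooth. By the projection formula, our complex is the tensor product of $\RHom(\E^\nu(\chi),\E^{\nu'}(\chi))$ with the perfect complex $R\Gamma(W_L^I,\LL^\vee\otimes\LL')$, which has Tor-amplitude in nonnegative degrees. So we may take $I=\emptyset$.

Write $\nu=wb_T$. Since $\E^\nu(\chi)\simeq\E^{b_T}(w^{-1}\chi)$, Proposition~\ref{prop:extreme}(2) shows that the complex vanishes unless $\E^{\nu'}(\chi)$ has a nonzero stalk at $b$. In that case $\nu'=w'b_T$, and by Corollary~\ref{cor:stalks} the complex is
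\[ \RHom_{J_b(\Qp)}\bigl(i_{B_b}^{J_b}(w^{-1}\chi),\,i_{B_b}^{J_b}(w'^{-1}\chi)\bigr). \]
By Frobenius reciprocity and the Bruhat filtration of the Jacquet module, it is filtered by the complexes $\RHom_{T(\Qp)}(vw^{-1}\chi,w'^{-1}\chi)$ for $v\in W_{M_b}$. Two characters with distinct reductions have no $\RHom$, since they differ by a unit at some element of the abelian group $T(\Qp)$. By regularity, only a term with $w=w'v$ can survive. There is one such term if $\nu=\nu'$, and none otherwise.
\end{proof}

\begin{corollary}\label{cor:split}
The filtration of Proposition~\ref{prop:filt} has a unique splitting
\[ \eta_V^\nu:T_V\E^\nu(\chi)\simeq\bigoplus_{\mu\in B(T)}\E^{\nu-\mu}(\chi)\boxtimes V[\mu]_\phi, \]
and $\eta^\nu_V$ is natural in $V$, $I$ and $L$.
\end{corollary}
\begin{proof}
Let $\mathcal C_n$ be the stable subcategory generated by the sheaves $\E^{\nu-\mu}(\chi)\boxtimes\LL$ with $\hgt\mu=n$. These subcategories are mutually orthogonal. So a finite filtration with $\gr_n\in\mathcal C_n$ splits uniquely, and the splittings identify a filtered map between two such objects with its associated graded map.
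\end{proof}

\section{Verdier Duality}\label{s:dual}
Put $\E_*^\nu(\chi):=\DD\,\E^\nu(\chi^{-1})$. By Corollary~\ref{cor:stalks} and (B3), we have $\E_*^{wb_T}(\chi)\simeq j_{b*}\sigma_b(w^{-1}\chi)$.

\begin{theorem}\label{thm:clean}
For $b\in B(G)_\un$ and $\chi$ generic regular, the map $j_{b!}\sigma_b(\chi)\to j_{b*}\sigma_b(\chi)$ is an isomorphism. Consequently $\DD\,\E^\nu(\chi)\simeq\E^\nu(\chi^{-1})$ for all $\nu$.
\end{theorem}

We must show that $j_{b*}\sigma_b(\chi)=\E_*^{b_T}(\chi)$ has no stalks away from $b$. By (B4) this sheaf is ULA, and its formation commutes with extension of scalars. By Nakayama's lemma we may assume $\Lambda=\Fl$. We first treat the strata that lie on no wall.

\begin{lemma}\label{lem:regular}
If $b'\ne b$ and $M_{b'}=T$, then $j_{b'}^*j_{b*}\sigma_b(\chi)=0$.
\end{lemma}
\begin{proof}
Put $A=j_{b*}\sigma_b(\chi)$. The element $b'$ comes from $M_{b'}=T$, so it is unramified and $J_{b'}=T$. Suppose that $N=j_{b'}^*A\otimes\mathcal L_{b'}$ is nonzero. For a small open pro-$p$ subgroup $K\subset T(\Qp)$, the direct summand $N^K$ of $N$ is a nonzero perfect complex. Its lowest cohomology group contains a character of $T(\Qp)$. By Proposition~\ref{prop:extreme}(2), we get a smooth character $\chi'$ with
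\begin{equation}\label{eq:nonzero}
\RHom(\E^{b'_T}(\chi'),A)\neq0.
\end{equation}

The map $\End(A)\to\Hom(j_{b!}\sigma_b(\chi),A)$ is bijective. So excursion operators act on $A$ by the same scalars as on $j_{b!}\sigma_b(\chi)\simeq\E^{b_T}(\chi)$. By Corollary~\ref{cor:exc} and \eqref{eq:nonzero}, the parameters $\phi$ and $\phi'$ of $\chi$ and $\chi'$ give the same scalars. Both have finite image of order prime to $\ell$, because $\ell\nmid|Q|$, and so both are semisimple. These scalars determine a semisimple parameter up to $\hat G$-conjugacy \cite[Proposition~VIII.3.8, \S VIII.4]{FS}. Lemma~\ref{lem:bruhat} now gives $\chi'\in W_G\chi$.

Thus $\chi'$ is generic regular, and $\E^{b'_T}(\chi')$ is supported at $b'$ by Corollary~\ref{cor:stalks}. Its stalk at $b$ is zero, which contradicts \eqref{eq:nonzero} by adjunction.
\end{proof}

\begin{lemma}\label{lem:support}
Let $V\in\Rep_\Lambda(\hat G)$, and suppose that $\hgt\mu\le h$ for all weights $\mu$ of $V$. If $A$ vanishes on $\cU_{c+h}$, then $T_VA$ vanishes on $\cU_c$.
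\end{lemma}
\begin{proof}
The sheaf $\cS_V$ is supported on modifications whose type $\mu$ has $\hgt\mu\le h$. Suppose that such a modification, at a divisor $D$, relates the bundles $\F_b$ and $\F_{b'}$. The weights of $\mathcal V=\bigwedge^{\dim U}\mathrm{Lie}\,G$ lie between $-2\hat\rho$ and $2\hat\rho$, and both extremes occur. So the largest slope of the vector bundle $\mathcal V_{\F_b}$ is $d_b$, and the modification gives an inclusion $\mathcal V_{\F_b}\subset\mathcal V_{\F_{b'}}(hD)$. Hence $d_b\le d_{b'}+h$. The lemma follows by base change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clean}]
Put $\nu=b_T$ and fix $c\ge d_b$. It suffices to show that $\E_*^\nu(\chi)|_{\cU_c}$ is supported at $b$. Let $\lambda$ be $m$ times the sum of the positive coroots, where $m$ is large. Let $V$ be the irreducible representation of $\hat G$ with highest weight $\lambda$, and put $h=\hgt\lambda$.

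Let $b_\lambda\in B(G)$ be the image of $\nu+\lambda$. Suppose that $b'$ lies in $\cU_{c+h}$ and in the closure of $b_\lambda$. Then $\nu_{b'}=\nu_b+\lambda+\theta$, where $\theta$ is a nonnegative combination of simple coroots with $\hgt\theta\le c$. Such $\theta$ lie in a bounded set that does not depend on $m$. So for large $m$, every such $b'$ has $M_{b'}=T$. By Lemma~\ref{lem:regular}, the natural map $\E^{\nu+\lambda}(\chi)\to\E_*^{\nu+\lambda}(\chi)$ is an isomorphism on $\cU_{c+h}$. By Lemma~\ref{lem:support},
\begin{equation}\label{eq:onU}
T_{V^\dagger}\E^{\nu+\lambda}(\chi)|_{\cU_c}\simeq T_{V^\dagger}\E_*^{\nu+\lambda}(\chi)|_{\cU_c}.
\end{equation}

By Corollary~\ref{cor:split}, $\E^\nu(\chi^{-1})$ is a direct summand of $T_V\E^{\nu+\lambda}(\chi^{-1})$. Dualizing and using (B5), we see that $\E_*^\nu(\chi)|_{\cU_c}$ is a retract of the right side of \eqref{eq:onU}. By Corollary~\ref{cor:split} again, the left side is a finite sum of sheaves $\E^{\nu'}(\chi)|_{\cU_c}$, each supported on at most one stratum. Since $\E_*^\nu(\chi)$ is a $*$-extension from $b$, the retraction is zero on every summand whose stalk at $b$ vanishes. So $\E_*^\nu(\chi)|_{\cU_c}$ is a retract of a sheaf supported at $b$.
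\end{proof}

\section{The Hecke Eigensheaf}\label{s:eigen}

\subsection{Composition of Hecke Operators}
Summing the isomorphisms of Corollary~\ref{cor:split} over $\nu$ gives
\[ \eta_V:T_V\nEis(\cS_{\phi_T})\simeq\nEis(\cS_{\phi_T})\boxtimes r_V\circ\phi^{\boxtimes I}, \]
natural in $V$ and $I$. One compatibility remains.

\begin{proposition}\label{prop:comp}
Under $T_{V\boxtimes V'}\simeq T_VT_{V'}$ we have $\eta_{V\boxtimes V'}=(\eta_V\boxtimes\mathrm{id})\circ T_V(\eta_{V'})$.
\end{proposition}
\begin{proof}
Fix $\nu$ and $V'$, and restrict both sides to $T_VT_{V'}\E^\nu(\chi)$. By Proposition~\ref{prop:orth}, they differ by an automorphism $u_V$ of $V\otimes V'$ that preserves each $(V\boxtimes V')[\mu]$ and commutes with $W_L^{I\sqcup I'}$. By Proposition~\ref{prop:filt}(2) and the proof of Corollary~\ref{cor:split}, $u_V$ preserves the filtration $V\otimes V'_{\le m}$ and is the identity on its graded pieces. It is therefore enough to show that $u_V$ preserves each $V[\mu]\otimes V'$. For then it preserves each $V[\mu]\otimes V'[\mu']$, and must be the identity.

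If $\phi_T$ is strongly $V$-regular, which is the case treated in \cite{Ham}, this follows at once from the equivariance of $u_V$.

In general, fix a vector and a covector of $V'$, and let $x_V\in\End(V)$ be the corresponding matrix coefficient of $u_V$. By naturality in $I$, $L$ and $V$, it depends only on the restriction of $V$ to the diagonal $\hat G$, and is natural for maps of $\hat G$-representations. So there is a linear form $x:\cO(\hat G)\to\Lambda$ with
\[ \langle\xi,x_Vv\rangle=x\bigl(g\mapsto\langle\xi,gv\rangle\bigr). \]
Take $V=V_1\boxtimes V_2$ with $V_1,V_2\in\Rep_\Lambda(\LG)$. Since $x_V$ commutes with $1\otimes\phi(\gamma)$ for $\gamma\in W_{\Qp}$, the form $x$ kills all the functions
\[ g\longmapsto\langle\xi_1,gv_1\rangle\,\langle\xi_2,(g\phi(\gamma)-\phi(\gamma)g)v_2\rangle. \]
These span the ideal of the scheme-theoretic centralizer $S\subset\hat G$ of $\phi$. So it suffices to show that $S\subset\hat T$, since then $x_V$ preserves the weight spaces of the diagonal $\hat T$.

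By Lemma~\ref{lem:bruhat} and regularity, $S(\Fl)\subset\hat B(\Fl)$. As $\Lambda$ is artinian, $S$ lies in the open cell $\hat U^-\times\hat T\times\hat U$. Conjugation by $\phi$ preserves the three factors. For any $\Lambda$-algebra $R$, the filtration by height on $\hat U(R)$ and $\hat U^-(R)$ has quotients that are sums of the modules $\hat{\mathfrak g}_\alpha\otimes R$. These quotients have no $W_{\Qp}$-invariants, because each $\psi_\alpha-1$ takes a unit value. Hence $S(R)\subset\hat T(R)$.
\end{proof}

\subsection{Integral and Rational Coefficients}\label{s:coeff}
Let $\cO$ be the ring of integers in a finite extension of $\mathbb Q_\ell(\sqrt p)$, with uniformizer $\varpi$. For the next lemma, compare \cite[Lemma~7.4]{CHZ}.

\begin{lemma}\label{lem:complete}
Reduction gives an equivalence $\Dlis^{\mathrm{ULA}}(\Bun_G,\cO)\simeq\varprojlim_n\D^{\mathrm{ULA}}(\Bun_G,\cO/\varpi^n)$. The same holds for objects with a continuous action of $W_{\Qp}^I$.
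\end{lemma}
\begin{proof}
Perfect complexes over $\cO$ are the same as compatible systems of perfect complexes over the rings $\cO/\varpi^n$. We apply this to $\RHom(C,-)$ for compact $C$, using (B4). It shows that $A\simeq\varprojlim A/\varpi^n$ if $A$ is ULA. It also shows that for a compatible system $(A_n)$ of ULA sheaves, $\varprojlim A_n$ is ULA and reduces to $A_n$. This gives the equivalence.

Continuous actions are defined by the condensed structure on $\RHom$. For compact $C$ and ULA $A$, this structure on the perfect complex $\RHom(C,A)$ is the $\ell$-adic one \cite[Proposition~IX.1.2]{FS}. So $\RHom(C,A)\simeq\varprojlim\RHom(C,A/\varpi^n)$ as condensed complexes. Writing an arbitrary $C$ as a colimit of compact objects gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first extend the results on the summands $\E^\nu(\chi)$ to all $\Lambda$.

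Let $\Lambda=\cO$. By the projection formula, the ULA sheaves $\E^\nu(\chi\bmod\varpi^n)$ form a compatible system. Let $\E^\nu(\chi)$ be its limit. By Proposition~\ref{prop:orth}, the spaces of isomorphisms
\[ \E^{wb_T}(\chi)\simeq j_{b!}\sigma_b(w^{-1}\chi),\qquad\DD\,\E^\nu(\chi)\simeq\E^\nu(\chi^{-1}) \]
modulo $\varpi^n$ are torsors under the finite group $(\cO/\varpi^n)^*$. So compatible choices exist, and by Lemma~\ref{lem:complete} and (B4) both isomorphisms hold over $\cO$. The filtrations and their unique splittings $\eta_V^\nu$ are compatible with reduction. By Lemma~\ref{lem:complete} and (B5) they lift to $\cO$, together with their compatibilities. If $b'$ is not the image of $\nu$ and $C\in\D(J_{b'}(\Qp),\cO)$ is compact, then
\begin{equation}\label{eq:shriek}
\RHom(j_{b'!}C,\E^\nu(\chi))=0,
\end{equation}
because this complex is perfect and vanishes modulo $\varpi$ by Theorem~\ref{thm:clean}.

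Now let $\Lambda$ be $\cO_F$ or $F$. On the Weil group of the splitting field $E$, the parameter $\phi_T$ factors through $E^*$ and kills an open pro-$p$ subgroup. So its image is finitely generated, and $\phi_T$ is defined over some $\cO\subset\cO_F$ as above. We define $\E^\nu(\chi)$ by extension of scalars. By (B4) and (B5), this preserves all the statements of the previous paragraph. Every object of $\Rep_\Lambda(\LG^I)$ comes from a large enough $\cO$. So does every morphism, after multiplication by a power of $\ell$ if $\Lambda=F$. Hence the filtrations and the $\eta_V^\nu$ are defined for all $V$, and by naturality they do not depend on the choices.

In all cases we put $\nEis(\cS_{\phi_T})=\bigoplus_\nu\E^\nu(\chi)$. The sum is locally finite, so it is also a product.

(1) This follows from Corollary~\ref{cor:stalks} and Lemma~\ref{lem:BT}.

(2) By Theorem~\ref{thm:clean} and \eqref{eq:shriek}, the $*$- and $!$-restrictions to $\Bun_G^b$ agree. They lie in degree $d_b=-\dim\Bun_G^b$, so the sheaf is perverse. The duality is the sum of the isomorphisms $\DD\,\E^\nu(\chi)\simeq\E^\nu(\chi^{-1})$.

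(3) Sum Proposition~\ref{prop:filt} over $\nu$. Then $\gr_n$ is the direct sum of the sheaves $\nEis(\cS_{\phi_T})\boxtimes(V_{\mathbf o}\circ\phi_T^{\boxtimes I})$ over the tuples $\mathbf o$ of degree $n$. So we obtain the stated filtration by ordering the tuples by degree.

(4) This is Corollary~\ref{cor:split} and Proposition~\ref{prop:comp}.

(5) For every $\Lambda$, the sheaves $\E^\nu(\chi)$ are mutually orthogonal, have no negative self-extensions, and have endomorphism ring $\Lambda$. Indeed, on a single stratum the proof of Proposition~\ref{prop:orth} applies unchanged, and between different strata we use \eqref{eq:shriek}. So two splittings differ by elements of the groups $\prod_\nu\Hom_{W_{\Qp}^I}(V_{\mathbf o},V_{\mathbf o'})$ with $\mathbf o\ne\mathbf o'$. The module $V_{\mathbf o}^\vee\otimes V_{\mathbf o'}$ has only nonzero weights, so it has no invariants if $\phi_T$ is strongly $V$-regular. If $V=\boxtimes_iV_i$, choose $i$ at which $\mathbf o$ and $\mathbf o'$ differ. If $\phi_T$ is strongly $V_i$-regular, then already the $i$th copy of $W_{\Qp}$ has no invariants.
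\end{proof}

\appendix
\section{Intertwining Operators in Rank One}\label{s:app}
Assume that $W_G=\{1,s\}$. Let $B^-=TU^-$ be the opposite Borel. Choose Haar measures on $U(\Qp)$ and $U^-(\Qp)$ that give compact open subgroups volume in $p^{\mathbb Z}$.

We use the following classical formula. Let $\theta$ be a unitary complex character of $T(\Qp)$ with $\theta\neq s\theta$, and form the characters $\psi_\alpha$ from its parameter. Then the composite of the standard intertwining operators $i_B^G(\theta)\to i_{B^-}^G(\theta)\to i_B^G(\theta)$ is the scalar
\begin{equation}\label{eq:KS}
c\cdot\prod_\alpha\frac{L(0,\psi_\alpha)}{L(1,\psi_\alpha)}.
\end{equation}
Here $\alpha$ runs over representatives of the Galois orbits of all coroots, and $c$ is a root of unity times an integral power of $\sqrt p$. This is the theorem of Keys and Shahidi \cite[\S3]{KS} that the two operators become mutually inverse when normalized by Artin $L$- and $\varepsilon$-factors. The constant $c$ collects the measures, the Langlands $\lambda$-factors, and the $\varepsilon$-factors, which occur in pairs for $\psi_\alpha$ and $\psi_\alpha^{-1}$. The formula is a computation with Gauss integrals on $\mathrm{SL}_2$ and $\mathrm{SU}_3$. We reduce it modulo $\ell$, using intertwining operators over general rings in the manner of Dat \cite{Dat}.

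\begin{proposition}\label{prop:inter}
If $\Lambda$ is torsion and $\chi$ is generic regular, then $i_B^G(\chi)\simeq i_B^G(s\chi)$.
\end{proposition}
\begin{proof}
Let $R$ be a $\mathbb Z[1/\sqrt p]$-algebra. Let $\theta:T(\Qp)\to R^*$ be a smooth character such that $\theta(t)-s\theta(t)$ is a unit for some $t$. The normalized Jacquet module of $i_B^G(\theta)$ for $B^-$ is an extension of $s\theta$ by $\theta$. The submodule comes from the functions supported on $BU^-$, and integration over $U^-$ identifies it with $\theta$. The action of $t$ splits this extension uniquely. By Frobenius reciprocity, the projection to $\theta$ gives a map $J:i_B^G(\theta)\to i_{B^-}^G(\theta)$. Exchanging $B$ and $B^-$ gives a map $J'$ in the other direction. In the same way $\End(i_B^G(\theta))=R$, so $J'J$ is a scalar $j(\theta)\in R$.

All of this commutes with extension of scalars. For $R=\mathbb C$, the maps $J$ and $J'$ are the standard intertwining operators, since those are given by the same integral on functions supported in the open cell \cite[\S IV.1]{Wal}.

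Let $\theta:T(\Qp)\to\overline{\mathbb Z}_\ell^*$ be the Teichm\"uller lift of the reduction of $\chi$; it has finite order. Lift $\sqrt p$ to $\overline{\mathbb Z}_\ell$, and choose an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$ that makes it positive. Then $j(\theta)$ is given by \eqref{eq:KS}. For $e\in\{0,1\}$, the number $L(e,\psi_\alpha)^{-1}$ is $1$ if $\psi_\alpha$ is ramified, and is $1-(\psi_\alpha|\cdot|_{E_\alpha}^e)(\mathrm{Frob})$ otherwise. So it is an $\ell$-adic unit unless $\psi_{-\alpha}$ reduces to $|\cdot|_{E_\alpha}^e$, which genericity excludes.

Thus $j(\theta)$ is a unit. It has the same image in $\Fl$ as $j(\chi)$, so $j(\chi)\in\Lambda^*$. By symmetry $JJ'$ is invertible as well. Hence $J$ is an isomorphism from $i_B^G(\chi)$ to $i_{B^-}^G(\chi)\simeq i_B^G(s\chi)$.
\end{proof}

\end{document}
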